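\documentclass[a4paper]{article}
\usepackage{amsmath,amssymb,latexsym}
\newcommand{\Hy}{\mathbb H^3}
\newcommand{\pf}{\noindent{\em Proof }\ }
\newcommand{\epf}{\hfill$\Box$\medskip}
\newtheorem{Theorem}{Theorem}
\newtheorem{Proposition}{Proposition}
\newtheorem{Lemma}{Lemma}
\newtheorem{Corollary}{Corollary}
\newtheorem{Remark}{Remark}

\begin{document}

\title{The Heegaard genus of 3-manifolds with 2-generated fundamental group}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

This article is concerned with compact orientable irreducible 3-manifolds whose fundamental group has rank two. One would like to know how far their Heegaard genus can exceed two. We show that it is bounded by a universal constant.

There are Seifert manifolds \cite{BZ} and graph manifolds \cite{W} of rank $2$ and genus $3$. In higher rank T.~Li \cite{Li} has found hyperbolic manifolds whose genus exceeds the rank by an arbitrary amount. M.~Boileau and R.~Weidmann \cite[Theorem 1]{BW} proved that a manifold of rank $2$ with non-trivial JSJ-decomposition has genus $2$ unless it belongs to one of three families. C.~Millichap and W.~Worden \cite{MW} showed that one of these families is empty. Of the other two, one consists of graph manifolds. The manifolds in the last family contain a hyperbolic piece that is only known to have a generating pair with a parabolic element, and these results give no bound on their genus.

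For hyperbolic manifolds it is an open question whether the genus is bounded by a function of the rank, see \cite{Ze}. The known bounds need a further hypothesis. In unpublished work reported in \cite{Sou}, I.~Agol treated closed manifolds of rank $2$ with a lower bound on the injectivity radius. I.~Biringer and J.~Souto \cite[Corollary 14.10]{BS} bounded the genus in terms of the rank and the injectivity radius, and M.~Zevenbergen \cite{Ze} settled the closed arithmetic case.

Our main result is the following. As in \cite{BW}, the symbols $D$, $A$ and $M\ddot o$ stand for the disk, the annulus and the M\"obius band, and the orders of the cone points are given in brackets.

\begin{Theorem}\label{main}
There is a constant $g_0$ such that every compact, orientable, irreducible 3-manifold $M$ with $\hbox{\rm rank}\,\pi_1(M)=2$ has Heegaard genus at most $g_0$. If the JSJ-decomposition of $M$ is non-trivial, then one of the following holds:
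\begin{enumerate}
\item The Heegaard genus of $M$ is $2$.
\item $M=S\cup_T H$, where $S$ is Seifert fibered over $D(p,q)$ or $A(p)$ and $H$ is hyperbolic of Heegaard genus at most $g_0-2$. The fibre of $S$ belongs to a generating pair of $\pi_1(H)$.
\item $M$ is the union of a Seifert manifold over $M\ddot o$ or $M\ddot o(p)$ and a Seifert manifold over $D(2,2l+1)$.
\end{enumerate}
\end{Theorem}

\begin{Remark}\rm
The list of cases is due to \cite{BW} and \cite{MW}. What is new is the bound, both in case 2 and for hyperbolic $M$. The proof gives no value for $g_0$, and it does not decide whether the manifolds of case 2 all have genus $2$.
\end{Remark}

It is conjectured that two-generator knots have tunnel number one. Theorem~\ref{main} gives a uniform bound, which also covers the satellite knots left open in \cite{BW}.

\begin{Corollary}\label{knots}
Every two-generator knot in $\mathbb S^3$ has tunnel number less than $g_0$.
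\end{Corollary}

C.~McMullen has conjectured that the rank bounds the radius of embedded balls in the convex core of a hyperbolic 3-manifold. We obtain the closed case in rank two.

\begin{Corollary}\label{balls}
If a closed orientable hyperbolic 3-manifold with 2-generated fundamental group contains an isometrically embedded ball of radius $r$, then $\cosh r\le 2g_0$.
\end{Corollary}

For a compact connected 3-manifold $X$ let $g(X)$ be the least genus of a handlebody from which $X$ is obtained by attaching 2-handles and 3-handles. This is the Heegaard genus with all of $\partial X$ on one side. When speaking of its genus or its submanifolds, we identify a hyperbolic manifold of finite volume with its compactification by tori. Theorem~\ref{main} is deduced from \cite{BW}, \cite{MW} and the following theorem.

\begin{Theorem}\label{hyp}
There is a constant $g_1$ such that $g(M)\le g_1$ for every orientable hyperbolic 3-manifold $M$ of finite volume, closed or cusped, whose fundamental group is 2-generated.
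\end{Theorem}

To prove it we take a geometric limit of counterexamples. In the limit we enlarge a short pair of elements to a malnormal subgroup, by steps that keep the Euler characteristic equal to $-1$. This leads to a submanifold of bounded genus, bounded by a surface of genus two, that carries the generators and all loops in a large ball. We then show that such a submanifold is $\pi_1$-injective unless its complement is very simple.

Several ideas come from elsewhere. The use of limits to study the rank follows \cite{Wh}, \cite{NS} and \cite{BS}. The perturbation of geodesics in section~\ref{deep} is R.~Canary's \cite{Ca2}. The wrapping of a surface around geodesics is due to D.~Calegari and D.~Gabai \cite{CG} and T.~Soma \cite{So}, and B.~Bowditch \cite{Bo2} has used wrapping to control convex cores. Lemma~\ref{chain} is related to the chain conditions of \cite{Bi}, Lemma~\ref{enclose} to a theorem of R.~Guzman and P.~Shalen \cite{GS}, and section~\ref{gf} to the convex combinations of \cite{BC}. We use geometrization, tameness \cite{Ag}, \cite{CG} and the compact core theorem freely.

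\section{Some group theoretic tools}

All 3-manifolds are orientable and all Kleinian groups are torsion-free. We call a countable group {\em admissible} if each of its finitely generated subgroups is isomorphic to a Kleinian group of infinite covolume. A non-trivial finitely generated subgroup $K$ of such a group is the fundamental group of a compact aspherical 3-manifold. We have $\chi(K)\le0$, with equality exactly when $K$ is abelian.

\begin{Lemma}\label{euler}
Let $K$ be a finitely generated subgroup of an admissible group $G$, with $\chi(K)=-1$.
\begin{enumerate}
\item If $t\in G$ and $K\cap tKt^{-1}\ne1$, then $\chi(\langle K,t\rangle)=-1$.
\item If $K$ is a non-trivial free product of two groups, then both are abelian.
\end{enumerate}
\end{Lemma}

\pf By \cite[Theorem 5.6]{PT}, if a group $K'\supset K$ is generated by elements $s$ for which $K\cap sKs^{-1}$ is infinite, then the first $L^2$-Betti numbers satisfy $b_1^{(2)}(K')\le b_1^{(2)}(K)$. For the groups considered here $b_1^{(2)}=-\chi$ by \cite{LL}. Hence $\chi(\langle K,t\rangle)\ge-1$, and equality holds because this group is not abelian. The second assertion follows from $\chi(K_1*K_2)=\chi(K_1)+\chi(K_2)-1$.\epf

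List the elements of $G$ as $t_1,t_2,\dots$, each occurring infinitely often. Put $K_1=K$. Let $K_{j+1}=\langle K_j,t_j\rangle$ if $K_j\cap t_jK_jt_j^{-1}\neq1$, and $K_{j+1}=K_j$ otherwise. The union of the $K_j$ is the smallest malnormal subgroup containing $K$, its {\em malnormal closure}. By Lemma~\ref{euler} every $K_j$ has Euler characteristic $-1$.

\begin{Lemma}\label{short}
There is a constant $L_0$ with the following property. If $\Gamma$ is a 2-generated Kleinian group of finite covolume, then there are non-commuting $a,b\in\Gamma$ that move some point of $\Hy$ by at most $L_0$, such that $\Gamma$ is generated
\begin{enumerate}
\item by the centralizers of $a$ and $b$, or
\item by the centralizer of $a$ and an element $h$ with $hah^{-1}=b$.
\end{enumerate}
\end{Lemma}

\pf We use \cite[Theorem 2.4]{KW}, which provides a constant $k$ such that the following holds. Suppose that $\Gamma$ is generated by non-trivial subgroups $U_1,\dots,U_n$ and elements $h_1,\dots,h_m$ with $n+m=2$, and is not their free product. Then one can conjugate the $U_i$ and change the $h_j$, keeping a generating system, so that (i) $d(X(U_1),X(U_2))<k$, or (ii) $d(X(U_1),h_1X(U_1))<k$, or (iii) some $h_j$ moves a point by less than $k$. Here $X(U)$ lies in the convex hull of the limit set of $U$ and the points moved at most $k$ by a non-trivial element of $U$.

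The group $\Gamma$ is freely indecomposable. Starting with a generating pair we get (iii). Replace the short generator by its centralizer and apply the theorem again. If (iii) occurs again, do the same with the second generator and apply it a third time. We end with (i) or (ii), where each $U_i$ is maximal abelian and contains a non-trivial element moving a point by less than $k$.

The sets $\{y: d(y,uy)\le k\}$ with $1\ne u\in U_i$ are nested tubes or nested horoballs. The largest one, belonging to $u_i$ say, contains $X(U_i)$. Put $a=u_1$, and put $b=u_2$ in case (i) and $b=h_1u_1h_1^{-1}$ in case (ii). These elements do not commute, since $\Gamma$ is not abelian and its maximal abelian subgroups are malnormal.\epf

\section{Some geometric lemmas}

For a Kleinian group $K$ we write $N_K=\Hy/K$ and denote the convex core by $C(K)$. A point is {\em $\varepsilon$-thick} if the injectivity radius there is at least $\varepsilon$. The {\em thin part} is defined by a fixed small Margulis number $\mu$; the {\em thick part} is the closure of its complement and is connected.

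If $\chi(K)=-1$, then $\partial C(K)$ is a hyperbolic surface of area at most $4\pi$ in its path metric. When $C(K)$ is 2-dimensional, $\partial C(K)$ means its double. We need the following standard fact.

\medskip\noindent (S) {\em For every small $\eta>0$ there is $L(\eta)$ with the following property. If $y$ is an $\eta$-thick point of a hyperbolic surface of area at most $4\pi$, then the component of the $\eta$-thick part containing $y$ has negative Euler characteristic, and its fundamental group is generated by loops at $y$ of length at most $L(\eta)$.}

\begin{Lemma}\label{boundary}
Let $J$ be a finitely generated non-abelian Kleinian group and let $\varepsilon>0$. There are constants $m$ and $L$ such that the following holds for every geometrically finite $K\supset J$ with $\chi(K)=-1$.
\begin{enumerate}
\item The $\varepsilon$-thick points of $N_K$ that lie on $\partial C(K)$ are covered by $m$ balls of radius $1$.
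\item At each of these points there are two loops of length at most $L$ that do not commute in $K$.
\end{enumerate}
\end{Lemma}

\pf We first find $\delta=\delta(J)>0$ such that every closed geodesic on $\partial C(K)$ of length less than $\delta$ is non-trivial in $K$. Let $\alpha$ be a counterexample. For small $\delta$ we may assume that $\alpha$ is simple. It then bounds an essential disk, which splits $K$ with abelian vertex groups by Lemma~\ref{euler}. As $J$ is not abelian, it fixes no vertex of the dual tree. So some lift $\Delta$ of the disk to the convex hull has limit points of $J$ on both sides.

The curve $\partial\Delta$ lies in a ball of radius $\delta$ about one of its points $y$, and it is null-homotopic in the intersection of this ball with the convex hull. Hence every geodesic joining limit points on different sides of $\Delta$ meets the ball. Seen from $y$, the limit set of $J$ therefore lies in two antipodal caps of radius $O(\delta)$ and meets both. For small $\delta$ this is impossible, because the limit set of a finitely generated non-elementary Kleinian group is uniformly perfect \cite{Po}.

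Fix a small $\eta<\min(\delta,\varepsilon)/2$. An $\varepsilon$-thick point $y$ of $N_K$ on $\partial C(K)$ is $\eta$-thick in this surface. The area bound now gives (1).

Let $F_0$ be the component of the $\eta$-thick part of the surface that contains $y$. Its boundary curves are non-trivial in $K$. Suppose that $\pi_1(F_0)$ has abelian image $E\subset K$. The boundary of the convex hull is equivariantly homeomorphic to the domain of discontinuity $\Omega(K)$. So $F_0$ embeds in $\Omega(K)/E\subset\Omega(E)/E$, with no boundary curve contractible there. But $\Omega(E)/E$ is a sphere, a torus or an open annulus, which forces $\chi(F_0)\ge0$. Thus $E$ is not abelian, and (2) follows from (S).\epf

\begin{Lemma}\label{chain}
In a finitely generated admissible group $G$, every ascending chain $K_1\subset K_2\subset\cdots$ of finitely generated subgroups with $\chi(K_j)=-1$ is eventually constant.
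\end{Lemma}

\pf By Thurston's theorems we can realize $G$ as a geometrically finite group of infinite covolume, and then all $K_j$ are geometrically finite. Let $\lambda_0$ denote the bottom of the spectrum of the Laplacian. We have $\lambda_0(N_{K_j})\ge\lambda_0(N_G)>0$. By \cite[Theorem A]{Ca1}, the product $\lambda_0(N_{K_j})\,{\rm vol}\,C(K_j)$ is at most a universal multiple of $|\chi(\partial C(K_j))|\le2$. So the volumes of the $C(K_j)$ are bounded.

Let $K$ be the union of the chain. The images of the $C(K_j)$ increase and have dense union in $C(K)$. Take finitely many thick points of $C(K)$, pairwise at distance at least $10$. After moving them slightly we can lift them to $C(K_j)$ for some $j$. Each lift is either the centre of an embedded ball of definite radius in $C(K_j)$, or is close to a point of $\partial C(K_j)$ of definite thickness. The volume bound and Lemma~\ref{boundary}, with $J=K_1$, bound the number of these points. Hence the thick part of $C(K)$ is compact. So $K$ is geometrically finite, and in particular finitely generated \cite{Bo1}.\epf

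\section{Some topological lemmas}

\begin{Lemma}\label{genus}
\begin{enumerate}
\item If $X_1$ and $X_2$ are glued along a compact surface with $k$ components, then $g(X_1\cup X_2)\le g(X_1)+g(X_2)+k-1$.
\item Attaching a 2-handle or performing a Dehn filling does not increase $g$.
\item If $X$ is cut along a disk, then each piece $X'$ satisfies $g(X')\le g(X)$.
\end{enumerate}
\end{Lemma}

\pf The number $g(X)$ is the least number of 1-handles in a handle decomposition with a single 0-handle. This gives (2). It also gives (1), since the gluing can be done with $k$ handles of index one and further handles of higher index. For (3), attach a 2-handle along the boundary of the disk. The result has $X'$ as a connected summand, and $g$ is additive by Haken's lemma \cite{CGo}.\epf

\begin{Lemma}\label{tori}
Let $M$ be hyperbolic of finite volume and let $U\subset M$ be a compact connected submanifold bounded by tori. If $\pi_1(U)$ has non-abelian image in $\pi_1(M)$, then $g(M)\le g(U)$.
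\end{Lemma}

\pf Push $U$ into the interior. Each torus of $\partial U$ cuts off a boundary collar, a solid torus, or a knot exterior contained in a ball. This piece cannot contain $U$. In the last case, replacing the knot exterior by a solid torus gives $M$ again, and changes the embedding of $U$ only within the ball. Doing this for one torus after another, we see that $M$ is obtained from $U$ by Dehn fillings.\epf

\begin{Lemma}\label{enclose}
Let $N^\circ$ be a complete 3-manifold of infinite volume and pinched negative curvature. Then $\pi_1(N^\circ)$ is admissible.

Suppose that $A\subset\pi_1(N^\circ)$ is finitely generated, that $\chi(A)=-1$, and that $A$ contains fundamental groups of three distinct torus cusps. Then $A$ is conjugate into $\pi_1(V^\circ)$ for a compact submanifold $V^\circ\subset N^\circ$ whose boundary is incompressible in $N^\circ$ and consists of tori and one surface of genus two.
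\end{Lemma}

\pf Every subgroup $\mathbb Z^2$ is conjugate into a cusp group. So an irreducible compact core of a cover of $N^\circ$ is atoroidal. If its group is not abelian, then its boundary does not consist of tori, as otherwise the cover would have finite volume. Admissibility now follows from Thurston's hyperbolization theorem.

By Lemma~\ref{euler}(2), every finitely generated group of Euler characteristic $-1$ between $A$ and $\pi_1(N^\circ)$ is freely indecomposable. Indeed, two of the three cusp groups would otherwise be conjugate into the same abelian factor.

As $A$ is finitely presented, its inclusion factors through the fundamental group of a compact connected submanifold. Compress the boundary of this submanifold as often as possible and fill in spheres. Since $A$ is freely indecomposable, the factorization survives in one component, up to conjugacy. We obtain a compact irreducible $Z\subset N^\circ$ with incompressible boundary such that, after conjugation, $A\subset\pi_1(Z)\subset\pi_1(N^\circ)$.

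Let $K$ be the malnormal closure of $A$ in $\pi_1(Z)$. By Lemma~\ref{chain} it is finitely generated with $\chi(K)=-1$. Let $\hat Z\to Z$ be the corresponding cover and $Y$ a compact core of $\hat Z$. Then $\partial Y$ is incompressible and consists of tori and one surface $S$ of genus two. As $Z$ is atoroidal, we may assume that the tori lie in $\partial\hat Z$.

Give $Z$ a metric with strictly convex boundary, and let $f:S\to Z$ have least area in its homotopy class. We use the results of \cite{FHS}, see in particular Theorem 5.1 and \S7 there. The lift $\hat f:S\to\hat Z$ is homotopic to a two-sided embedding, so it is an embedding unless $S$ bounds a twisted $I$-bundle in $\hat Z$. The latter is not the case: $\pi_1(Y)$ contains $\mathbb Z^2$, and the other side of $S$ has fundamental group $\pi_1(S)$. So we can assume that $\hat f(S)$ is the frontier of $Y$.

The lifts of $f$ to the universal cover are area minimizing planes. If two of them meet, then their intersection is non-compact. The intersection of their stabilizers acts cocompactly on it and is therefore non-trivial. By malnormality the two planes differ by an element of $K$. As $\hat f$ is an embedding, it follows that $f$ is an embedding.

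Again by malnormality, every component of the preimage of $f(S)$ in $\hat Z$ other than $\hat f(S)$ is a plane. These planes are properly embedded, so they miss the compact set $Y$. Hence $Y$ covers a component $V^\circ$ of $Z$ cut along $f(S)$. The degree is one, because it is one over $f(S)$.\epf

\section{Submanifolds that carry a large ball}\label{deep}

Fix a pointed hyperbolic 3-manifold $(N',p')$ with non-abelian fundamental group, and three distinct primitive closed geodesics in it. At each of their finitely many crossing points, move the strands apart by small isometries and let the metric follow the strands, as in \cite{Ca2}. This yields a link $\gamma$ with three components and a metric $\sigma$ that is $C^2$-close to the hyperbolic one. The link is geodesic for $\sigma$, and $\sigma$ is hyperbolic near $\gamma$.

In a thin tube about $\gamma$ we have $\sigma=d\rho^2+\sinh^2\!\rho\,d\theta^2+\cosh^2\!\rho\,dz^2$. Replace $\sinh$ and $\cosh$ by positive increasing strictly convex functions on $(-\infty,\rho_0]$ that agree with them near $\rho_0$ and are exponential near $-\infty$. This gives a complete metric $\sigma^\circ$ of pinched negative curvature on $N'-\gamma$, see \cite{Ko}. Choose $r$ such that $\gamma$ and all these changes lie in the ball $B(p',r-1)$.

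If a pointed hyperbolic manifold $(M,p)$ is close enough to $(N',p')$ in the geometric topology, we can copy $\gamma$, $\sigma$ and $\sigma^\circ$ to $M$. We interpolate so that both metrics are the given hyperbolic one outside $B(p,r)$. Call such an $(M,p)$ {\em marked}, and write $X^\circ=X-\gamma$ for $X\subset M$. There are $\kappa>0$ and $0<\varepsilon_0<1$, the same for all marked manifolds, with these properties:
\begin{itemize}
\item $\sigma$ and $\sigma^\circ$ have pinched curvature at most $-\kappa$;
\item a loop in $M^\circ$ of length at most $\varepsilon_0$, based at distance $r+1$ from $p$, is contractible in $M^\circ$.
\end{itemize}
Put $c=\sqrt{2/\kappa}$, fix a small $\eta\le\varepsilon_0/4c$, and set
$$D=r+2+2cL(\eta).$$
Let $\Theta$ be the image of $\pi_1(B(p,D)^\circ)$ in $\pi_1(M^\circ)$.

For the rest of this section $M$ is marked and has finite volume. A compact connected submanifold $V\subset M$ is {\em deep} if $\gamma$ lies in its interior, its frontier is a closed surface $\Sigma$ of genus two, and the image of $\pi_1(V^\circ)$ in $\pi_1(M^\circ)$ contains a conjugate of $\Theta$. In that case $\chi(V)=-1$. We write $W$ for the closure of $M-V$.

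\begin{Lemma}\label{jsj}
Let $V$ be deep and suppose that $g(M)>g(V)+3$. Then $\Sigma$ is incompressible in $M^\circ$, and the subgroup $A=\pi_1(V^\circ)$ of $\pi_1(M^\circ)$ has the following properties.
\begin{enumerate}
\item $A\cap tAt^{-1}$ is abelian for all $t\notin A$.
\item There is a deep $V^+\supset V$ with $g(V^+)\le g(V)+6$ such that the image of $\pi_1(V^+-\gamma)$ contains every $t$ with $A\cap tAt^{-1}\ne1$.
\end{enumerate}
\end{Lemma}

\pf The components of $\gamma$ are distinct closed geodesics for $\sigma$. So a connected submanifold containing two of them has non-abelian image in $\pi_1(M)$. Suppose that $\Sigma$ has a compressing disk in $M^\circ$. If it lies in $W$, attach it to $V$ as a 2-handle. If it lies in $V$, cut along it and keep a piece that contains two components of $\gamma$. In both cases we get a submanifold bounded by tori, and Lemmas~\ref{genus} and~\ref{tori} give $g(M)\le g(V)$. Hence $\Sigma$ is incompressible in $M^\circ$.

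Let $\Phi$ be the union of those components of the characteristic submanifold of $(W,\Sigma)$ that meet $\Sigma$, see \cite{JS2}. Since $M^\circ$ is hyperbolizable, each of them is a solid torus, a copy of $T^2\times I$, or an $I$-bundle $P$ with $\chi(P)<0$.

Suppose that such a $P$ occurs. Its horizontal boundary is an essential subsurface of $\Sigma$, so $\chi(P)=-1$. The frontier of $V\cup P$ then has Euler characteristic $0$. It contains no sphere, as each of its components contains an essential curve. So it consists of tori, and $g(M)\le g(V\cup P)\le g(V)+3$, a contradiction.

Thus all components of $\Phi$ have abelian fundamental group, and $\Phi\cap\Sigma$ consists of annuli. By maximality of $\Phi$ no two of them are parallel, so there are at most three. Lemma~\ref{genus} gives $g(V\cup\Phi)\le g(V)+6$. The frontier of $V\cup\Phi$ consists of a surface of genus two and possibly some tori. Each torus contains a curve that is essential in $M^\circ$, so it cuts off a solid torus or a boundary collar in $W$. Adding these pieces to $V\cup\Phi$ gives $V^+$.

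In the universal cover of $M^\circ$ let $\tilde V$ be the lift of $V^\circ$ stabilized by $A$. Let $t\notin A$, and let $K\subset A\cap tAt^{-1}$ be a free group of rank one or two. Then $K$ stabilizes every lift of $W$ between $\tilde V$ and $t\tilde V$, together with the two boundary planes facing $\tilde V$ and $t\tilde V$. For each such lift this gives an essential map $(F\times I,F\times\partial I)\to(W,\Sigma)$, where $F$ is a compact surface with $\pi_1(F)=K$. By the enclosing theorem of \cite{JS2} the map can be homotoped into $\Phi$.

So $K$ is abelian, which proves (1). Moreover the two planes are joined by a lift of a component of $\Phi$. Hence $\tilde V$ and $t\tilde V$ lie in the same lift of $V^+-\gamma$, which proves (2).\epf

\begin{Proposition}\label{inj}
Let $V$ be deep and suppose that $g(M)>g(V)+3$. Then $V$ is aspherical and $\pi_1(V)\to\pi_1(M)$ is injective.
\end{Proposition}

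\pf We work with the open manifold $M$, so that $V$ may contain cusps. Let $X^\circ\to M^\circ$ be the cover corresponding to $A=\pi_1(V^\circ)$. By tameness, $X^\circ=V^\circ\cup\Sigma\times[0,\infty)$.

We may assume that $\Theta\subset A$. The components of the preimage of $B(p,D)^\circ$ in $X^\circ$ will be called {\em sheets}. They correspond to the double cosets $At\Theta$, and the sheet of $t$ carries the subgroup $A\cap t\Theta t^{-1}$. The {\em principal} sheet, for $t=1$, is mapped homeomorphically. Lemma~\ref{jsj}(1) shows:

\medskip\noindent $(*)$ {\em Every non-principal sheet has abelian image in $\pi_1(X^\circ)$.}

\medskip
Put $\gamma$ back into the principal sheet. The three ends that are filled in are the ends of $V^\circ$ at $\gamma$, since $X^\circ$ has no other torus ends over $\gamma$. So the result is $X=V\cup\Sigma\times[0,\infty)$. Give $X$ the metric $\sigma$ on the principal sheet and the lift of $\sigma^\circ$ elsewhere. It is complete and has pinched curvature at most $-\kappa$. In particular $V$ is aspherical. The natural map $X\to(M,\sigma)$ is a local isometry, except over $B(p,r)$ in the non-principal sheets.

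Suppose that $\pi_1(X)\to\pi_1(M)$ has non-trivial kernel. Being normal in a non-elementary group, the kernel contains an element represented by a closed geodesic. Closed geodesics of $(M,\sigma)$ are essential. So the underlying primitive geodesic $\ell\subset X$ contains a point $z$ over $B(p,r)$ in a non-principal sheet $U$. We shall contradict $(*)$ by wrapping a surface around $\ell$.

\medskip\noindent{\bf 1. Step:} {\em The surface.} Move the strands of $\ell$ slightly at the points where they cross each other or $\gamma$, keeping them geodesic near these points. A small conformal change, supported away from the other strands, makes the new curve a geodesic. So we can assume that $\lambda=\gamma\cup\ell$ is a geodesic link and that $z$ is as before. The curvature is now at most $-\kappa/2$, and lengths have changed by a factor of at most $2$.

Choose $s$ so large that $\ell$ lies on the inner side of $F=\Sigma\times\{s\}$. The surface $F$ is $\pi_1$-injective in $X^\circ$, and hence in $X-\lambda$.

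Let $\hat Y$ be the metric completion of the universal cover $Y$ of $X-\lambda$. At a point over $\lambda$ its tangent cone is the product of a line and the universal branched cover of a plane, and so is CAT$(0)$. By \cite[Theorem 1.3]{Al}, $Y$ is contractible and $\hat Y$ is CAT$(-\kappa/2)$.

By \cite[Theorem 1]{MB}, for every isometric action of a closed surface group on a complete CAT$(-1)$ space there is an equivariant 1-Lipschitz map from $\mathbb H^2$, for a suitable Fuchsian action. We get a hyperbolic metric on $F$ and an equivariant $c$-Lipschitz map $\mathbb H^2\to\hat Y$. It descends to a $c$-Lipschitz map $f_0:F\to X$.

Small balls about points of $\hat Y-Y$ meet $Y$ in contractible sets. Working over a fine triangulation of $F$, we can therefore approximate the equivariant map arbitrarily well by one with values in $Y$. This gives a map $f:F\to X-\lambda$, as close to $f_0$ as we wish, which is homotopic in $X-\lambda$ to the inclusion.

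\medskip\noindent{\bf 2. Step:} {\em The surface meets $U$ over $B(p,r)$.} Let $U_0\subset U$ be the component of the preimage of $B(p,r)^\circ$ that contains $z$. The image of $\pi_1(B(p,r)^\circ)$ in $\pi_1(M^\circ)$ contains three distinct cusp groups, so it is not virtually abelian. By $(*)$ the covering $U_0\to B(p,r)^\circ$ has infinite degree.

The points of $U_0$ with the same image as $z$ form an infinite discrete closed set. They do not go out the cusps of $V^\circ$, so they go out $\Sigma\times[0,\infty)$. Hence there is a path $\omega$ in $U_0$ from $z$ to a point that lies beyond $F$ and outside the image of the homotopy from $F$ to $f$. The homotopy misses both endpoints of $\omega$, and $\omega$ has odd intersection number with $F$. Thus $f(F)$ meets $\omega$.

\medskip\noindent{\bf 3. Step:} {\em Short loops.} The map $f$ is $\pi_1$-injective into $X^\circ$. By $(*)$ its image is not contained in $U$. Together with the second step this gives a point $q\in F$ such that $f_0(q)$ lies in $U$, over a point at distance $r+1$ from $p$.

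A loop at $q$ of length at most $L(\eta)$ is sent by $f_0$ to a loop of $\sigma^\circ$-length at most $2cL(\eta)$. By the choice of $D$ this loop stays in $U$, a definite distance from its frontier. It is therefore homotopic in $U$ to the image of the loop under $f$.

If the loop at $q$ has length less than $2\eta$, then its image has $\sigma^\circ$-length at most $\varepsilon_0$ and is contractible in $X^\circ$. So the loop is trivial in $F$. Thus $q$ is $\eta$-thick in $F$. By (S) there are two non-commuting loops at $q$ of length at most $L(\eta)$. Their images lie in $U$ and do not commute in $\pi_1(X^\circ)$. This contradicts $(*)$.\epf

\section{The proof of Theorem~\ref{hyp}}

Suppose that $M_n=\Hy/\Gamma_n$ are manifolds of finite volume with $\Gamma_n$ 2-generated and $g(M_n)\to\infty$. We pass to subsequences without further mention.

Choose $a_n,b_n\in\Gamma_n$ as in Lemma~\ref{short}, and conjugate so that they move a fixed point $x\in\Hy$ by at most $L_0$. We also write $x$ for its images in the quotients. Since $a_n$ and $b_n$ do not commute, the Margulis lemma bounds the injectivity radius at $x$ from below. So $\Gamma_n$ converges geometrically to a Kleinian group $G$, and $a_n$, $b_n$ converge to non-commuting elements $a,b\in G$. Put $N=\Hy/G$. Each compact subset of $N$ is mapped into $M_n$, for large $n$, by embeddings $\phi_n$ whose pull-back metrics converge smoothly to that of $N$.

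If $a$ is loxodromic, then the axis of $a_n$ stays at bounded distance from $x$. In case 1 of Lemma~\ref{short} we then replace $a_n$ by a generator of its centralizer, and we treat $b$ likewise. In case 2 the elements $a$ and $b$ are of the same type. If they are loxodromic, then $h_n$ can be chosen in its coset to move $x$ a bounded amount, and we replace $(a_n,b_n)$ by a generator of the centralizer of $a_n$ together with $h_n$. In this way we arrange:

\medskip\noindent $(**)$ {\em $\Gamma_n$ is generated by $a_n$, $b_n$, the centralizers of those of them whose limit is parabolic, and, if both limits are parabolic, possibly an element $h_n$ with $h_na_nh_n^{-1}=b_n$.}

\medskip
If $a$ is parabolic, let $T(a)\subset\Hy$ be the horoball at its fixed point that covers a component of the thin part of $N$. It is the limit of the corresponding tubes or horoballs $T_n(a)$ for $\Gamma_n$. The stabilizer of $T_n(a)$ is the centralizer of $a_n$. The same notation is used for $b$.

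If $N$ had finite volume, then Lemma~\ref{tori}, applied to the image of a compact core, would bound $g(M_n)$. So $N$ has infinite volume and $G$ is admissible. The group $J=\langle a,b\rangle$ is non-abelian and 2-generated, hence $\chi(J)=-1$. Let $K_\infty=\bigcup K_j$ be its malnormal closure in $G$, with $K_1=J$ and $\chi(K_j)=-1$.

\subsection{The malnormal closure is not geometrically finite}\label{gf}

Suppose that $K=K_\infty$ is geometrically finite. By malnormality, $K$ contains the full stabilizer in $G$ of each of its parabolic fixed points, and two such points that are equivalent under $G$ are equivalent under $K$. So the cusps of $N_K$ have closed horoball neighbourhoods $Q_1,\dots,Q_k$ that are mapped homeomorphically onto distinct components of the thin part of $N$.

Shrink the horoballs over the $Q_i$ by distance $1$. Let $C_0\subset N_K$ be the quotient of the convex hull of the shrunken horoballs, the limit set of $K$ and the orbit $Kx$. Then $C_0$ is the union of the shrunken cusps and a compact set. This follows from geometrical finiteness and the following observation at a cusp of rank one. Put the cusp at $\infty$ in the upper half space. The rest of the set whose hull we take then lies over a strip of bounded width. Hence, below the horoball, the hull also lies over a strip of bounded width.

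The 1-neighbourhood of $C_0$ is strictly convex. Smoothing the distance function on a compact set \cite{GW}, we enlarge it slightly to a submanifold $C\ne N_K$ with smooth strictly convex boundary such that $C-\bigcup Q_i$ is relatively compact. Let $O$ be a relatively compact open subset of $C$ that contains the closure of $C-\bigcup Q_i$. We also let $O$ contain the geodesic loops $a$ and $b$ at $x$ and, where defined, the segments from $x$ to $T(a)$ and $T(b)$.

The boundaries of the thin parts of $M_n$ converge smoothly to those of $N$. After a correction tending to the identity, $\phi_n$ therefore maps $O\cap Q_i$ onto an open subset of a component $Q_{i,n}$ of the thin part of $M_n$. Different $i$ may give the same component, but then the open subsets are disjoint.

Glue to $O$ one copy of each of these components, along these open subsets. We obtain a connected manifold $C_n$ with non-empty boundary and an immersion $C_n\to M_n$. The induced metric is complete, and for large $n$ the boundary is strictly convex. Hence the universal cover of $C_n$ develops homeomorphically onto a closed convex proper subset of $\Hy$, see \cite{CEG}. This subset is invariant under the image of $\pi_1(C_n,x)$ in $\Gamma_n$.

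That image contains $a_n$ and $b_n$. It contains the centralizers in $(**)$, because whole components of the thin part were attached. It also contains $h_n$: if $h_n$ occurs, then $T_n(a)$ and $T_n(b)$ cover the same component, and this was attached only once. So the image is $\Gamma_n$. But a lattice leaves no non-empty closed convex proper subset of $\Hy$ invariant. This contradiction shows that $K_\infty$ is not geometrically finite.

\subsection{Finding large balls}

\begin{Lemma}\label{large}
There are points $p_i\in N$, leaving every compact set, such that $(N,p_i)$ converges to a manifold $(N',p')$ with non-abelian fundamental group and the following holds. For every $R$ and infinitely many $i$ there is a $j$ such that the preimage of $B(p_i,R)$ in $C(K_j)$ is a non-empty finite cover of this ball and is disjoint from $\partial C(K_j)$.
\end{Lemma}

\pf It suffices to find non-commuting loops of bounded length at the $p_i$ in order to get the limit $N'$ on a subsequence. We distinguish two cases.

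\medskip\noindent{\bf 1. Case:} {\em Some $K=K_j$ is geometrically infinite.} We use two results of \cite{Ca3}, which apply by tameness. The injectivity radius of $N_K$ is bounded above on $C(K)$. Moreover, as $N$ has infinite volume, the covering theorem shows that $C(K)\to N$ has finite fibres.

Choose thick points $y_i\in C(K)$ that leave every compact set. For each $\varepsilon$ the $\varepsilon$-thick points on $\partial C(K)$ form a compact set. So the distance from $y_i$ to $\partial C(K)$ tends to infinity. A geometric limit of $(N_K,y_i)$ therefore has bounded injectivity radius everywhere, and so has non-abelian fundamental group. Thus there are non-commuting loops of bounded length at $y_i$, and hence at its image $p_i\in N$.

If the $p_i$ accumulated at a point, that point would have infinitely many preimages in $C(K)$. So the $p_i$ leave every compact set. They are uniformly thick, while the image of $\partial C(K)$ meets the $\varepsilon$-thick part of $N$ in a compact set for each $\varepsilon$. Hence $B(p_i,R)$ misses this image for large $i$, and the assertion follows.

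\medskip\noindent{\bf 2. Case:} {\em All $K_j$ are geometrically finite.} By section~\ref{gf} the chain is not eventually constant. By Lemma~\ref{chain} it is not contained in a finitely generated subgroup of $G$. Let $I_j\subset N$ be the image of $C(K_j)$ and $S_j$ the image of $\partial C(K_j)$. The maps $C(K_j)\to N$ are proper, the sets $I_j$ increase, and the frontier of $I_j$ lies in $S_j$.

We claim that the thick points of $\bigcup S_j$ form an unbounded set. Otherwise they lie in a compact connected submanifold $Z$ of the thick part. We can assume that all components of the complement of $Z$ in the thick part are unbounded. Each $I_j$ meets the thick part in a compact set and has no frontier in these components, so it misses them. Hence all $I_j$ lie in the union of $Z$ with the finitely many thin components that meet $Z$. This union has finitely generated fundamental group and carries all $K_j$, a contradiction.

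Choose thick points $p_i\in\bigcup S_j$ that leave every compact set. Lemma~\ref{boundary}(2) provides non-commuting loops of bounded length at $p_i$. Given $R$, all points of the balls $B(p_i,R)$ are $\varepsilon$-thick for some $\varepsilon=\varepsilon(R)$. By Lemma~\ref{boundary}(1), the $\varepsilon$-thick points of each $S_j$ are covered by $m$ balls of radius $1$, with $m$ independent of $j$.

Take $m+1$ of the $p_i$, with arbitrarily large indices and pairwise more than $2R+2$ apart. For large $j$ they all lie in $I_j$, and one of the balls $B(p_i,R)$ misses $S_j$. The preimage of this ball in $C(K_j)$ is a finite cover by properness.\epf

\subsection{Constructing a deep submanifold}

Apply section~\ref{deep} to $(N',p')$. This fixes $\gamma$, $r$ and $D$. Decreasing $\mu$ only shrinks the regions $T(a)$, $T(b)$, $T_n(a)$, $T_n(b)$ and does not change their stabilizers. So we may assume that in every marked manifold the link $\gamma$ misses the thin part.

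Choose an open ball $\mathcal B\subset\Hy$ about $x$ that contains $ax$ and $bx$. If $a$ is parabolic, we also let $\mathcal B$ contain an interior point $y$ of $T(a)$ together with $ay$, and likewise for $b$. Let $d>0$ exceed the distance from $x$ to the convex hull of the limit set of $J$.

By Lemma~\ref{large} with $R=D+d+3$, there are a point $p=p_i$ and a group $K=K_j$ as in that lemma such that $(N,p)$ is marked and $B(p,r+1)$ misses the image of $\mathcal B$. Fix a compact connected submanifold $U$ with $B(p,D+1)\subset U\subset B(p,D+2)$.

Let $C\subset N_K$ be the closed $d$-neighbourhood of $C(K)$. It contains the geodesic loops $a$ and $b$ at $x$. The preimage of $U$ in $C$ is a finite cover of $U$ and lies in the interior of $C$. Let $\tilde\gamma$ be the preimage of $\gamma$ in $C$. It is a compact link.

The inclusion $C-\tilde\gamma\subset N_K-\tilde\gamma$ is a homotopy equivalence. It factors through the complement in $N_K$ of the full preimage of $\gamma$, which is a cover of $N^\circ=N-\gamma$. Hence $A_0=\pi_1(C-\tilde\gamma,x)$ injects into $\pi_1(N^\circ,x)$. The manifold $N_K-\tilde\gamma$ is tame. It is also aspherical, as one sees by using $\sigma^\circ$ over $U$ inside $C$ and the hyperbolic metric elsewhere. So $A_0$ is finitely generated and $\chi(A_0)=\chi(K)=-1$.

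The group $A_0$ contains the classes $a^\circ$ and $b^\circ$ of the two geodesic loops. It also contains a subgroup of finite index in a conjugate $\Theta'$ of the image of $\pi_1(U^\circ)$. Adding finitely many generators of $\Theta'$ one at a time, we see from Lemma~\ref{euler} that $\langle A_0,\Theta'\rangle$ has Euler characteristic $-1$. It contains cusp groups of the three components of $\gamma$. So Lemma~\ref{enclose} applies and gives a submanifold $V^\circ\subset N^\circ$.

Each boundary torus of $V^\circ$ cuts off a cusp of $N^\circ$, and the three cusps at $\gamma$ occur among these. Fill in these three cusps and $\gamma$, and push the other tori out to horospherical tori in the thin part. We obtain a compact submanifold $V\subset N$, which does not depend on $n$.

For large $n$ the manifold $(M_n,\phi_n(p))$ is marked, with link $\gamma=\phi_n(\gamma)$. Each boundary torus of $\phi_n(V)$ cuts off a Margulis tube or a cusp of $M_n$. Adding these gives a submanifold $V_n$ with $g(V_n)\le g(V)$. The groups and homotopies used above are supported in a compact subset of $N^\circ$. Hence $V_n$ is deep. Moreover, a conjugate $A$ of the image of $\pi_1(V_n^\circ)$ in $\pi_1(M_n^\circ,x)$ contains the classes $a_n^\circ$ and $b_n^\circ$ of the geodesic loops $a_n$ and $b_n$.

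Fix a large $n$ with $g(M_n)>g(V)+9$, and let $V_n^+$ be given by Lemma~\ref{jsj}. We claim that $\pi_1(V_n^+)\to\Gamma_n$ is surjective.

The convex sets $\mathcal B$, $T_n(a)$ and $T_n(b)$, where defined, miss the preimage of $\gamma$ in $\Hy$. Lift $\mathcal B$ to the universal cover of $M_n^\circ$, and lift $T_n(a)$ and $T_n(b)$ so that they meet the lift of $\mathcal B$. By the choice of $\mathcal B$, the element $a_n^\circ$ preserves the lift of $T_n(a)$, and likewise for $b$. The stabilizer of this lift maps isomorphically onto the centralizer of $a_n$. So every element of this centralizer has a lift that commutes with $a_n^\circ$, and the same holds for $b$. If $h_n$ occurs in $(**)$, it has a lift that carries the lift of $T_n(a)$ to that of $T_n(b)$. This lift conjugates $a_n^\circ$ to $b_n^\circ$.

Thus every generator in $(**)$ has a lift $t\in\pi_1(M_n^\circ)$ with $A\cap tAt^{-1}\neq1$. The claim follows from Lemma~\ref{jsj}(2).

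On the other hand $V_n^+$ is deep and $g(M_n)>g(V_n^+)+3$. By Proposition~\ref{inj} it is aspherical and $\pi_1$-injective. So $V_n^+\to M_n$ is a homotopy equivalence. This is impossible, as $\chi(V_n^+)=-1$ and $\chi(M_n)=0$. Theorem~\ref{hyp} is proved.\epf

\section{Heegaard genus}

It remains to derive Theorem~\ref{main} and the corollaries.

\medskip\noindent{\em Proof of Theorem~\ref{main}}\ \ By \cite[Lemma 5.4]{JS1}, either $M$ is a handlebody of genus two, or $\chi(M)=0$. In the second case $\partial M$ is empty or consists of incompressible tori.

If $M$ is hyperbolic, then Theorem~\ref{hyp} applies. If $M$ is Seifert fibered, then the group of its base orbifold is 2-generated. This bounds the topology of the base and the number of cone points \cite{PRZ}. So $M$ is a Dehn filling of one of finitely many circle bundles, and $g(M)$ is bounded by Lemma~\ref{genus}. Sol manifolds are torus bundles or unions of two twisted $I$-bundles, and have genus at most $4$.

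By geometrization, any other $M$ has a non-trivial JSJ-decomposition. By \cite[Theorem 1]{BW} and \cite[Corollary 1.3]{MW}, either it has genus $2$ or it decomposes as in case 2 or 3, where in case 2 the group $\pi_1(H)$ has the stated generating pair. In case 3 Lemma~\ref{genus} bounds $g(M)$. In case 2 Theorem~\ref{hyp} gives $g(H)\le g_1$, and so $g(M)\le g(S)+g(H)\le g_1+2$. Let $g_0$ be the largest of these bounds.\epf

\noindent{\em Proof of Corollaries~\ref{knots} and~\ref{balls}}\ \ A knot exterior is irreducible, and its Heegaard genus is the tunnel number plus one. This gives Corollary~\ref{knots}. By \cite{BCW}, a closed orientable hyperbolic 3-manifold of Heegaard genus $g$ that contains an embedded ball of radius $r$ satisfies $\cosh r\le2g$. This gives Corollary~\ref{balls}.\epf

{\footnotesize
\begin{thebibliography}{XXXX}

\bibitem[Ag]{Ag} I. Agol, \emph{Tameness of hyperbolic 3-manifolds}, arXiv:math/0405568.

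\bibitem[Al]{Al} D. Allcock, \emph{Completions, branched covers, Artin groups and singularity theory}, Duke Math. J. \textbf{162}, 2013; arXiv:1106.3459.

\bibitem[BCW]{BCW} D. Bachman, D. Cooper and M. White, \emph{Large embedded balls and Heegaard genus in negative curvature}, Algebr. Geom. Topol. \textbf{4}, 2004, 31--47.

\bibitem[BC]{BC} M. Baker and D. Cooper, \emph{A combination theorem for convex hyperbolic manifolds, with applications to surfaces in 3-manifolds}, J. Topol. \textbf{1}, 2008, 603--642.

\bibitem[Bi]{Bi} I. Biringer, \emph{Subgroups of bounded rank in hyperbolic 3-manifold groups}, arXiv:2401.01328.

\bibitem[BS]{BS} I. Biringer and J. Souto, \emph{Thick hyperbolic 3-manifolds with bounded rank}, arXiv:1708.01774.

\bibitem[BW]{BW} M. Boileau and R. Weidmann, \emph{The structure of 3-manifolds with two-generated fundamental group}, Topology \textbf{44}, 2005, 283--320; arXiv:math/0111327.

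\bibitem[BZ]{BZ} M. Boileau and H. Zieschang, \emph{Heegaard genus of closed orientable Seifert 3-manifolds}, Invent. Math. \textbf{76}, 1984, 455--468.

\bibitem[Bo1]{Bo1} B. Bowditch, \emph{Geometrical finiteness for hyperbolic groups}, J. Funct. Anal. \textbf{113}, 1993, 245--317.

\bibitem[Bo2]{Bo2} B. Bowditch, \emph{An upper bound for injectivity radii in convex cores}, Groups Geom. Dyn. \textbf{7}, 2013, 109--126.

\bibitem[CG]{CG} D. Calegari and D. Gabai, \emph{Shrinkwrapping and the taming of hyperbolic 3-manifolds}, J. Amer. Math. Soc. \textbf{19}, 2006, 385--446.

\bibitem[Ca1]{Ca1} R. Canary, \emph{On the Laplacian and the geometry of hyperbolic 3-manifolds}, J. Differential Geom. \textbf{36}, 1992, 349--367.

\bibitem[Ca2]{Ca2} R. Canary, \emph{Ends of hyperbolic 3-manifolds}, J. Amer. Math. Soc. \textbf{6}, 1993, 1--35.

\bibitem[Ca3]{Ca3} R. Canary, \emph{A covering theorem for hyperbolic 3-manifolds and its applications}, Topology \textbf{35}, 1996, 751--778.

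\bibitem[CEG]{CEG} R. Canary, D. Epstein and P. Green, \emph{Notes on notes of Thurston}, London Math. Soc. Lecture Note Ser. \textbf{111}, 1987, 3--92.

\bibitem[CGo]{CGo} A. Casson and C. Gordon, \emph{Reducing Heegaard splittings}, Topology Appl. \textbf{27}, 1987, 275--283.

\bibitem[FHS]{FHS} M. Freedman, J. Hass and P. Scott, \emph{Least area incompressible surfaces in 3-manifolds}, Invent. Math. \textbf{71}, 1983, 609--642.

\bibitem[GW]{GW} R. Greene and H. Wu, \emph{$C^\infty$ convex functions and manifolds of positive curvature}, Acta Math. \textbf{137}, 1976, 209--245.

\bibitem[GS]{GS} R. Guzman and P. Shalen, \emph{Actualizing subgroups of 3-manifold groups in homologically small submanifolds}, arXiv:2502.07122.

\bibitem[JS1]{JS1} W. Jaco and P. Shalen, \emph{Peripheral structure of 3-manifolds}, Invent. Math. \textbf{38}, 1976, 55--87.

\bibitem[JS2]{JS2} W. Jaco and P. Shalen, \emph{Seifert fibered spaces in 3-manifolds}, Mem. Amer. Math. Soc. \textbf{21}, No. 220, 1979.

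\bibitem[KW]{KW} I. Kapovich and R. Weidmann, \emph{Freely indecomposable groups acting on hyperbolic spaces}, Internat. J. Algebra Comput. \textbf{14}, 2004, 115--171.

\bibitem[Ko]{Ko} S. Kojima, \emph{Isometry transformations of hyperbolic 3-manifolds}, Topology Appl. \textbf{29}, 1988, 297--307.

\bibitem[Li]{Li} T. Li, \emph{Rank and genus of 3-manifolds}, J. Amer. Math. Soc. \textbf{26}, 2013, 777--829.

\bibitem[LL]{LL} J. Lott and W. L\"uck, \emph{$L^2$-topological invariants of 3-manifolds}, Invent. Math. \textbf{120}, 1995, 15--60.

\bibitem[MB]{MB} F. Martin-Baillon, \emph{Dominating CAT$(-1)$ surface group representations by Fuchsian ones}, arXiv:2011.03954.

\bibitem[MW]{MW} C. Millichap and W. Worden, \emph{Hidden symmetries and commensurability of 2-bridge link complements}, Pacific J. Math. \textbf{285}, 2016, 453--484.

\bibitem[NS]{NS} H. Namazi and J. Souto, \emph{Heegaard splittings and pseudo-Anosov maps}, Geom. Funct. Anal. \textbf{19}, 2009, 1195--1228.

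\bibitem[PRZ]{PRZ} N. Peczynski, G. Rosenberger and H. Zieschang, \emph{\"Uber Erzeugende ebener diskontinuierlicher Gruppen}, Invent. Math. \textbf{29}, 1975, 161--180.

\bibitem[PT]{PT} J. Peterson and A. Thom, \emph{Group cocycles and the ring of affiliated operators}, Invent. Math. \textbf{185}, 2011, 561--592.

\bibitem[Po]{Po} Ch. Pommerenke, \emph{On uniformly perfect sets and Fuchsian groups}, Analysis \textbf{4}, 1984, 299--321.

\bibitem[So]{So} T. Soma, \emph{Existence of ruled wrappings in hyperbolic 3-manifolds}, Geom. Topol. \textbf{10}, 2006, 1173--1184.

\bibitem[Sou]{Sou} J. Souto, \emph{Geometry, Heegaard splittings and rank of the fundamental group of hyperbolic 3-manifolds}, Geom. Topol. Monogr. \textbf{12}, 2007, 351--399.

\bibitem[W]{W} R. Weidmann, \emph{Some 3-manifolds with 2-generated fundamental group}, Arch. Math. \textbf{81}, 2003, 589--595.

\bibitem[Wh]{Wh} M. White, \emph{Injectivity radius and fundamental groups of hyperbolic 3-manifolds}, Comm. Anal. Geom. \textbf{10}, 2002, 377--395.

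\bibitem[Ze]{Ze} M. Zevenbergen, \emph{Arithmetic hyperbolic manifolds with bounded rank}, arXiv:2610.18841.

\end{thebibliography}}
\end{document}
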